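# Tight Communication Separations for Truthful Auctions with Two Bidders

Claude

*Autonomous unpublished manuscript*

## Abstract

We consider selling $m$ items to two bidders with submodular valuations. A second-price auction for the grand bundle is truthful and obtains half of the optimal welfare, while protocols that ignore incentives obtain $13/17$ of it with polynomial communication.

We show that the second-price auction is optimal. For every fixed $\varepsilon>0$, a deterministic truthful $(1/2+\varepsilon)$-approximation requires $2^{\Omega(m)}$ communication. For XOS valuations, the same holds even for randomized, universally truthful mechanisms. The best previous impossibility for two XOS bidders was $3/4-1/240$ [Assadi et al., 2020], and no separation was known for two submodular bidders.

## 1 Introduction

An auctioneer has $m$ items to divide between Alice and Bob, each of whom privately knows a value for every bundle. The goal is to maximize *welfare*, the sum of the two values. A valuation takes exponentially many bits to write down, so a first question is how much welfare a short conversation can secure. If the bidders are honest, polynomial communication secures $3/4$ of the optimum for XOS valuations [Fei09], and $13/17$ for submodular valuations [FV10].

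Now suppose that the bidders follow the protocol only when it is in their interest. One truthful option is to sell all items together in a second-price auction, which secures $1/2$ of the optimum. For submodular bidders, no deterministic truthful mechanism with polynomial communication is known to do better. For XOS bidders, no universally truthful one is known to do better either.

This leads to the question we study: *can a communication-efficient truthful mechanism beat the grand-bundle auction?* The answer is no.

**Theorem** (see Theorems 3.5 and 3.10). *For every fixed $\varepsilon>0$, each of the following requires $2^{\Omega(m)}$ communication:*

1. *a deterministic truthful $(1/2+\varepsilon)$-approximation for two submodular bidders;*
2. *a universally truthful $(1/2+\varepsilon)$-approximation for two XOS bidders.*

Truthfulness here is the weak, ex-post Nash notion. Both the constant $1/2$ and the order of the exponent are optimal.

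The theorem has two further consequences.

- Adding bidders who value nothing extends it to every $n\ge2$. Honest protocols achieve $1-1/e>1/2$ for any number of XOS bidders [Fei09], so truthful and non-truthful protocols are separated for every $n\ge 2$ in both classes.
- Qiu [Qiu26] gives a universally truthful $0.618$-approximation for two submodular bidders with polynomial communication. So randomization strictly helps ex-post truthful combinatorial auctions. Dobzinski, Ron and Vondrák [DRV22] note that such a separation was not known.

### 1.1 Context and Related Work

The communication complexity of welfare maximization was first studied by Nisan and Segal [NS06]. Without incentives, beating $1/2$ is hard for two subadditive bidders [EFN+19], and beating $17/18$ is hard for two submodular bidders [DV13]. Strong lower bounds are known for restricted truthful mechanisms, such as those using only value queries [Dob11] or those based on VCG [QW24].

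For unrestricted truthful mechanisms, the main tool is due to Dobzinski [Dob16]. He shows that a low-communication mechanism on a rich domain presents few different menus, and deduces a reduction from two-bidder mechanisms to simultaneous protocols.

The closest prior work is that of Assadi, Khandeparkar, Saxena and Weinberg [AKSW20]. They use this reduction to rule out beating $3/4-1/240$ for two XOS bidders, even with universal truthfulness. That route cannot reach $1/2$, because simultaneous protocols achieve $23/32$ [BMW18].

Ron, Thomas, Weinberg and Zhang [RTWZ24] obtain stronger constants by also allowing single-minded bidders. They prove a bound of about $0.618$ for two bidders who are XOS or single-minded, and about $0.366$ for three who are subadditive or single-minded. They ask whether a separation beyond two bidders is possible without single-minded bidders.

**Dominant strategies and shattering.** Our approach comes from a different problem. Rubinstein, Saxena, Thomas, Weinberg and Zhao [RST+21] separate ex-post from dominant-strategy implementation by embedding the Index problem in an auction. Bob holds an exponentially long table, and Alice's type points into it. A counting argument shows that short messages leave most entries *shattered*, meaning that they can still take every value. Incentives then forbid the mechanism from relying on a shattered entry. Later work [DRV22, Qiu26] proves hardness of approximation for dominant-strategy mechanisms.

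We apply the shattering argument to menus in place of nodes of a game tree. The entries of our table name items that Bob secretly wants.

**Other ingredients.** Our menu-counting lemma refines an argument of [Dob16]. Rewarding a bundle on a bidder's menu follows [Dob11], and restoring submodularity with a concave term follows [NS06]. Our hidden penalties resemble the low-rank sets of Balcan and Harvey [BH11]. We also use the isolation argument of [MVV87] and the passage to a spread family from [ALWZ20]. Our distribution of item values is a version of the two-envelopes puzzle.

### 1.2 Summary and Roadmap

We determine the best truthful approximation for two bidders in both settings above. Section 2 gives definitions. Sections 3.1–3.4 develop and prove the submodular bound, and Section 3.5 treats randomized mechanisms for XOS bidders. The appendices verify submodularity and count menus.

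## 2 Preliminaries

Let $M$ be a set of $m$ items. A *valuation* is a monotone function $v:2^M\to\mathbb R_{\ge0}$ with $v(\emptyset)=0$. It is *submodular* if the marginal value $v(S\cup\{e\})-v(S)$ is nonincreasing in $S\not\ni e$. It is *XOS* if it is a maximum of nonnegative additive functions. Every submodular valuation is XOS. We identify a vector $a\in\mathbb R^M$ with the additive function $a(S)=\sum_{e\in S}a_e$.

As usual, values have bounded precision. We take them to be multiples of $4^{-m}$ in $[0,4^m]$. The lower bounds carry over to any larger domain.

A deterministic *mechanism* is a protocol whose transcript determines disjoint bundles and payments for the two bidders. Its *cost* $C$ is the maximum length of a transcript. It is *truthful* if, for every valuation of the other bidder, each bidder maximizes value minus payment by acting according to their own valuation. We make no other assumption on payments.

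A mechanism is an *$\alpha$-approximation* if its welfare is always at least $\alpha$ times the optimum. A *universally truthful* mechanism of cost $C$ is a distribution over truthful mechanisms of cost at most $C$. Its welfare is measured in expectation.

Fix Alice's valuation $a$. By truthfulness, Bob's payment depends only on the bundle $S$ he receives. Call it $Q_a(S)$, with $Q_a(S)=\infty$ if no report gives him $S$. The function $Q_a$ is Bob's *menu*. With valuation $v$, he receives a bundle maximizing $v-Q_a$. Alice's menu is defined symmetrically.

Throughout, $\varepsilon\le1/2$ is fixed and $m$ is large. Asymptotic notation may hide dependence on $\varepsilon$. By making some items worthless, we may assume that $m$ is a power of two. We write $x_+=\max(x,0)$.

## 3 Tight Separation of Truthful and Non-Truthful Auctions

### 3.1 Building Up to the Hard Instance

#### 3.1.1 Attempt One

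Let Alice be additive and let Bob be arbitrary. This is an Index problem: Alice sends her short type, and Bob looks up the best allocation. VCG payments make this protocol truthful on that domain.

However, Alice's VCG menu reveals all of Bob's valuation. If Alice may also be submodular, a low-communication mechanism cannot present so many menus. Her menu is then only a short summary of Bob's type, and it must leave most of a long table shattered. We would like this uncertainty to cost welfare.

#### 3.1.2 Attempt Two

Let both bidders be nearly additive, with high values on different items. Add a table to Bob's valuation whose $j$-th entry says: "if I receive roughly what I would get against Alice's $j$-th type, then I also want item $e_j$."

Suppose that this entry is shattered. Alice's bundle is determined by her type and her menu, so it cannot depend on $e_j$. It must therefore avoid *every* item that Bob could obtain at a moderate price. This defeats auctions that sell the items one at a time.

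It does not defeat a mechanism that lets Bob choose first from a fixed menu. There, Bob can predict his bundle, so only one entry of his table matters. We need an instance in which any good bundle for Bob depends heavily on Alice's type.

### 3.2 Construction and Intuition

Let $L\ge12/\varepsilon$ be a power of two, and set
$$H=L/2,\qquad W=2L^L,\qquad c=W^{-2},\qquad \beta=16L/c,\qquad \eta=c/\beta .$$

Each item $e$ independently draws a *level* $\ell_e\in\{1,\dots,L\}$, with $\Pr[\ell_e=\ell]=\theta L^{-\ell}$. The normalizing constant satisfies $L-1\le\theta\le L$. Before noise, the two bidders' values are
$$(a_e,b_e)=\begin{cases}(L^{\ell_e},\,L^{\ell_e-1})&\text{if $\ell_e$ is odd,}\\ (L^{\ell_e-1},\,L^{\ell_e})&\text{if $\ell_e$ is even.}\end{cases}$$
We then add independent noise. To $a_e$ we add a uniform multiple of $2^{-m}$ in $[0,1)$, and to $b_e$ a uniform multiple of $1/\beta$ in $[0,1)$. All item values lie in $[1,W]$.

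Our unit of welfare is $\mu=\theta m\ge 20m$. In expectation, each level contributes $\mu$ to $\sum_eL^{\ell_e}$. The lower values $L^{\ell_e-1}$ total only $\mu$ over all levels. Call $(a,b)$ *rich* if $\sum_eL^{\ell_e}\ge(L-1)\mu$. This holds with probability $1-o(1)$.

**Intuition.** Alice cannot distinguish level $2k-1$ from level $2k$, so Bob's menu cannot either. If he can buy the level-$2k$ items, which he should win, then he can also threaten the level-$(2k-1)$ items, which Alice should win. By Attempt Two, she must then give those up. So the mechanism collects only one level out of each pair.

Bob, in turn, cannot distinguish level $2k$ from level $2k+1$. This makes good bundles unpredictable to him, as we now show. Define
$$\operatorname{val}(T)=b(T)+a(M\setminus T).$$
With $b$ fixed, say that $T$ *fits* $a$ if $\operatorname{val}(T)\ge(H+4)\mu$. Let $\bar a_e=\mathbb E[a_e\mid b_e]$, and call $b$ *typical* if $\sum_e\max(b_e,\bar a_e)\le(H+3)\mu$.

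**Lemma 3.1.** *The vector $b$ is typical with probability $1-o(1)$. For every typical $b$ and every bundle $T$, we have $\Pr[T\text{ fits }a\mid b]\le e^{-8cm}$.*

*Proof.* The value $b_e$ reveals only which of the sets $\{1\},\{2,3\},\dots,\{L-2,L-1\},\{L\}$ contains $\ell_e$. Before noise, each of these $H+1$ sets contributes at most $\theta(1+1/L)$ to either bidder's expected value. Thus
$$\mathbb E\max(b_e,\bar a_e)\le(H+1)(1+1/L)\theta+1\le(H+2)\theta .$$
The first claim follows from the law of large numbers.

Given $b$, the values $a_e$ are independent. For every $S$ and either choice of sign, Hoeffding's inequality gives
$$\Pr\big[\pm(a(S)-\bar a(S))\ge2m\ \big|\ b\big]\le e^{-8cm}. \tag{1}$$
For typical $b$ we have $\mathbb E[\operatorname{val}(T)\mid b]\le(H+3)\mu$, which gives the second claim. ∎

Bob's noise ensures that few bundles are nearly optimal for him. Given prices $Q$, define
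$$\operatorname{gap}(S)=\max_{S'}\big(b(S')-Q(S')\big)-\big(b(S)-Q(S)\big).$$
Call $S$ a *candidate* if $\operatorname{gap}(S)\le\eta m$.

**Lemma 3.2.** *Suppose that $Q$ depends only on $a$. With probability at least $1-1/(4L)$, there are at most $e^{2cm}$ candidates.*

*Proof.* Fix $a$ and the levels, and let $\Phi=\sum_Se^{-\beta\operatorname{gap}(S)}\ge1$. Consider the distribution that gives $S$ probability $e^{-\beta\operatorname{gap}(S)}/\Phi$. Its entropy is at least $\ln\Phi$. Its entropy is also at most $\sum_eh(p_e)$, where $p_e=\Pr[e\in S]$ and $h$ is binary entropy in nats.

Fix all noise except that of $b_e$. Either $p_e$ is identically $0$ or $1$, or $p_e=1/(1+\exp(-t))$ with $t=\beta b_e+\text{const}$. In the latter case, $t$ is uniform on $\beta$ points with unit spacing.

The function $t\mapsto h(1/(1+\exp(-t)))$ is unimodal, with maximum $\ln2$ and integral $\pi^2/3$. Its sum over these points is therefore less than $4$. So $\mathbb E\ln\Phi\le4m/\beta$.

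By Markov's inequality, $\Phi\le e^{cm}$ with probability at least $1-1/(4L)$. Each candidate contributes at least $e^{-cm}$ to $\Phi$. ∎

The next lemma says that Alice's bundle depends on Bob only through a short summary. We prove it in Appendix B.

**Lemma 3.3 (Signatures).** *Consider a truthful mechanism of cost $C$ whose domain contains all submodular valuations. There is a map $\sigma$ from Bob's valuations to at most $2^{m^3C}$ "signatures," and for each signature $s$ a set of "decisive" vectors $a$, with the following properties.*

1. *If $a$ is decisive for $s$, then Alice with valuation $a$ receives the same bundle against every $v$ with $\sigma(v)=s$.*
2. *For all $s$ and $b$, we have $\Pr[a\text{ is not decisive for }s\mid b]\le m2^{-m}$.*

Suppose that Bob's valuation $v_x$ is specified by a table $x=(x_j)_j$, where entry $x_j$ comes from a finite set of *options*. The *class* of $x$ is the set of tables whose valuations have the same signature as $v_x$. A class *shatters* index $j$ if every option for $x_j$ occurs in it.

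Part 1 of the next lemma is the counting argument of [RST+21].

**Lemma 3.4 (Shattering).** *Let $K\ge m^6\max(C,1)$.*

1. *Suppose that $x$ has independent entries, and each option has probability at least $m^{-2}$. With probability $1-o(1)$, the class of $x$ shatters all but $2K/m$ indices.*
2. *Let $a^1,\dots,a^K$ be independent, each failing to be decisive for any given signature with probability at most $2^{-m/2}$. With probability $1-o(1)$, for every signature all but $K/m$ of them are decisive.*

*Proof.* There are at most $2^{K/m^3}$ classes. With probability $1-o(1)$, the class of $x$ therefore has probability at least $2^{-2K/m^3}$. A class with $u$ unshattered indices has probability at most $(1-m^{-2})^u$. Hence $u\le2K/m$.

For part 2, a fixed signature fails with probability at most $(em\,2^{-m/2})^{K/m}$. Take a union bound over the signatures. ∎

### 3.3 Technical Considerations

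It remains to store the table in a submodular valuation that is close to $b$. There are two difficulties.

First, Bob may have very different bundles of nearly equal utility, and we must control which one he takes. Each entry of the table will add a small bonus around one chosen bundle. Lemmas 3.1 and 3.2 keep the bonuses of different entries apart.

Second, an item with high marginal value at a bundle must have high marginal value at all its subsets. The bundles of exponentially many entries may overlap, and their effects could add up there. We will pass to bundles that share a *kernel* and are spread out elsewhere. Outside the kernel, only small sets lie near many of them, so the combined effect can be capped cheaply.

### 3.4 Separation for Submodular Bidders

**Theorem 3.5.** *Every deterministic truthful $(1/2+\varepsilon)$-approximation for two submodular bidders has cost $2^{\Omega(m)}$.*

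Fix such a mechanism. Suppose that $(a,b)$ is rich, Alice has valuation $a$, and Bob's valuation $v$ satisfies $b\le v\le b+\mu$. Then their bundles $A$ and $S$ satisfy
$$a(A)+b(S)\ \ge\ (1/2+\varepsilon)(L-1)\mu-\mu\ \ge\ (H+6)\mu. \tag{2}$$
We will contradict (2).

**The items Bob can threaten.** Let
$$q(S)=\frac{\eta}{m}\,|S|\,(2m-|S|).$$
This function is monotone, submodular and at most $\eta m$. Let $T_0$ be Bob's bundle on the profile $(a,b+q)$. In this subsection, gaps and candidates refer to the prices $Q_a-q$, so $\operatorname{gap}(T_0)=0$.

Call $T$ a *target* if $\operatorname{gap}(T)\le W$ and $\operatorname{val}(T)\ge(H+5)\mu$. Let $N$ be the union of all targets. Every target is a candidate. By (2), $T_0$ is a target whenever $(a,b)$ is rich.

**Lemma 3.6.** $\ \mathbb E\big[b(T_0)\mathbf 1[\text{rich}]+a(M\setminus N)\big]\le(H+2)\mu.$

*Proof.* Suppose that $(a,b)$ is rich, $\ell_e=2k$ and $e\in T_0$. Lower $\ell_e$ to $2k-1$, keeping everything else fixed, including the noise.

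This leaves $a$ unchanged, and hence Bob's menu too. It lowers $b_e$ by at most $W$. So the old $T_0$ now has gap at most $W$, and by (2) it still has $\operatorname{val}\ge(H+6)\mu-W$. It is therefore a target of the new pair. Thus
$$\Pr[\text{rich and }e\in T_0\mid\ell_e=2k]+\Pr[e\notin N\mid\ell_e=2k-1]\le1 .$$

Since $\Pr[\ell_e=\ell]\,L^\ell=\theta$, the higher values $L^{\ell_e}$ contribute at most $H\theta m=H\mu$ to the expectation. The lower values contribute at most $\mu$, and the noise at most $2m$. ∎

Call $(a,b)$ *hard* if it is rich, has at most $e^{2cm}$ candidates, and satisfies
$$b(T_0)+a(M\setminus N)\le(H+3)\mu. \tag{3}$$
By Markov's inequality and Lemmas 3.2 and 3.6, a pair is hard with probability at least $\frac1{H+3}-\frac1{4L}-o(1)$. We can therefore **fix a typical $b$** such that $\Pr[\text{hard}\mid b]\ge1/(2L)$.

**Finding a kernel.** Choose a constant power of two $\delta<1$ so small that $d=\lceil2\ln(e/\delta)/c\rceil$ satisfies $16Wd\delta\le1$. Let $\rho=\delta m$. Next choose a constant $\xi>0$ so small that $2d\xi\le\delta$, and $M$ has at most $e^{c\rho/4}$ subsets of size below $2\xi m$. Set
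$$K=\lfloor e^{c\rho/4}\rfloor=2^{\Omega(m)}.$$
Assume for contradiction that $C\le K/m^6$.

For each $a$ such that $(a,b)$ is hard, choose a target $T_e\ni e$ for every $e\in N$. Let $\mathcal T=\{T_0\}\cup\{T_e:e\in N\}$. Build a set $U$, starting from $\emptyset$, by adding a member of $\mathcal T$ whenever it contributes at least $\xi m$ new items. Then $U$ is a union of at most $1/\xi$ members of $\mathcal T$, and
$$|T\setminus U|<\xi m\qquad\text{for all }T\in\mathcal T. \tag{4}$$

Now start with $Z=\emptyset$, and with the distribution of $a$ given $b$ and hardness. While some $Y\subseteq M\setminus Z$ of size $\rho$ has $\Pr[Y\subseteq U]>e^{-c\rho}$, add $Y$ to $Z$ and condition on $Y\subseteq U$. The final distribution $\nu$ has three properties:

- $Z\subseteq U$ always holds.
- $\nu(Y\subseteq U)\le e^{-c\rho}$ for every $Y\subseteq M\setminus Z$ of size $\rho$.
- $\nu(a)\le2Le^{cm}\Pr[a\mid b]$ for every $a$, because there are at most $m/\rho$ conditioning steps.

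We draw Alice's types from $\nu$. A superscript $j$ marks the objects belonging to $a^j$.

**Lemma 3.7.** *There are $a^1,\dots,a^K$ in the support of $\nu$ with the following properties.*

- **(a)** *For $i\ne j$, no candidate of $a^i$ fits $a^j$. Neither $Z$ nor $\emptyset$ fits any $a^j$.*
- **(b)** *For any $d$ distinct indices, the sets $U^j$ have fewer than $\rho$ common items outside $Z$.*
- **(c)** *If $i\ne j$, $T\in\mathcal T^i$ and $|T\setminus Z|\ge2\rho$, then $|T\setminus U^j|\ge2\xi m$.*
- **(d)** *For every signature, all but $K/m$ of the $a^j$ are decisive.*

*Proof.* Sample the types independently. We show that each property fails with probability $o(1)$.

By Lemma 3.1, property (a) fails with probability at most $K^2(e^{2cm}+2)\cdot2Le^{cm}\cdot e^{-8cm}$.

Property (b) fails with probability at most $\binom m\rho K^de^{-c\rho d}\le\exp\big(\rho\ln(e/\delta)-\tfrac34c\rho d\big)$.

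For (c), fix $a^i$, the set $T$, and a possible value $E$ of $T\setminus U^j$ with $|E|<2\xi m\le\rho$. If $T\setminus U^j=E$, then $U^j$ contains $T\setminus(Z\cup E)$. This is a fixed set of at least $\rho$ items outside $Z$. So (c) fails with probability at most $K^2(m+1)e^{c\rho/4}e^{-c\rho}$.

Finally, $2Le^{cm}\cdot m2^{-m}\le2^{-m/2}$, so Lemmas 3.3 and 3.4 give (d). ∎

Call $j$ *inner* if some $T\in\mathcal T^j$ has $|T\setminus Z|<2\rho$, and *outer* otherwise. Let $J$ be a set of at least $K/2$ indices of the same kind. We speak of the inner case and the outer case accordingly.

**Bob's table.** The options for an index $j\in J$ are:

- $(T,\bot)$ for each $T\in\mathcal T^j$;
- in the outer case only, $(T^j_e,e)$ for each $e\in N^j\setminus U^j$.

Each index has at most $2m+1$ options. Put $R=m/W$, $r=2W^2/\eta$ and $D=4Wd$. For a table $x=((X_j,e_j))_{j\in J}$, define
$$v_x=b+q+F_x+G_x,\qquad\text{where}\qquad F_x(S)=\frac\eta m\sum_{j\in J}\big(R-|S\triangle X_j|\big)_+^2 .$$
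In the inner case, $G_x=0$. In the outer case,
$$G_x(S)=2D\min\big(|S\setminus Z|,2\rho\big)-\mathbf 1\big[|S\setminus Z|\ge2\rho\big]\,p_x(S),$$
$$p_x(S)=4W\sum_{j:\,e_j\ne\bot}\mathbf 1[e_j\notin S]\left(1-\frac{|S\setminus(Z\cup X_j)|}{r}\right)_+ .$$

The term $F_x$ draws Bob toward $X_j$. The term $p_x$ penalizes him for being near $X_j$ without holding $e_j$. By (4) and $Z\subseteq U^j$,
$$\text{the $j$-th term of }p_x(S)\text{ is nonzero only if }\ |S\setminus U^j|<r+\xi m\le2\xi m. \tag{5}$$

Appendix A verifies the following.

**Lemma 3.8.** *Each $v_x$ is a submodular valuation with $b\le v_x\le b+\mu$. At every bundle, at most one term of $F_x$ is nonzero.*

We next show that Alice's $j$-th type makes Bob act on the $j$-th entry.

**Lemma 3.9.** *For every table $x$ and every $j\in J$, Bob's bundle $S$ on the profile $(a^j,v_x)$ satisfies $|S\triangle X_j|\le r/2$. If $e_j\ne\bot$, then $e_j\in S$.*

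*Proof.* By Lemma 3.8, $F_x$ attains its maximum at $X_j$. So does $G_x$. This is trivial in the inner case. In the outer case, $|X_j\setminus Z|\ge2\rho$, and we claim that $p_x(X_j)=0$. The $j$-th term, if present, vanishes because $e_j\in X_j$. The other terms vanish by (5) and Lemma 3.7(c).

Bob weakly prefers $S$ to the target $X_j$. Hence
$$\operatorname{gap}(S)+\big(F_x(X_j)-F_x(S)\big)+\big(G_x(X_j)-G_x(S)\big)\le\operatorname{gap}(X_j)\le W .$$
All three terms on the left are nonnegative, so each is at most $W$.

The first term shows that $S$ is a candidate of $a^j$. For $i\ne j$, every bundle within distance $R$ of $X_i$ fits $a^i$, since moving one item changes $\operatorname{val}$ by at most $W$. By Lemma 3.7(a), only the $j$-th term of $F_x(S)$ can be nonzero.

The second term is therefore at least $(\eta/W)\min(|S\triangle X_j|,R)$. For large $m$, this gives $|S\triangle X_j|\le W^2/\eta=r/2$.

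Finally, suppose that $e_j\ne\bot$ and $e_j\notin S$. If $|S\setminus Z|<2\rho$, the third term is at least $2D$. Otherwise it equals $p_x(S)\ge2W$. Both are impossible. ∎

*Proof of Theorem 3.5.* Apply Lemma 3.4 to a uniformly random table. Together with Lemma 3.7(d), it gives a class and an index $j\in J$ such that the class shatters $j$ and $a^j$ is decisive for its signature. So Alice, with type $a^j$, receives the same bundle $A$ against every table in the class.

Every option $(T,\bot)$ occurs at index $j$ in the class. The bidders' bundles are disjoint, so Lemma 3.9 gives $|A\cap T|\le r/2$ for all $T\in\mathcal T^j$. Consequently,
$$|A\cap U^j|\le r/(2\xi)=O(1).$$

*Inner case.* Choose $T\in\mathcal T^j$ with $|T\setminus Z|<2\rho$, and a table in the class with $x_j=(T,\bot)$. Bob's bundle $S$ differs from $T$ in $O(1)$ items. Since $Z\subseteq U^j$ and $Z$ does not fit $a^j$,
$$a^j(A)+b(S)\le a^j(M\setminus Z)+b(Z)+2\rho W+O(1)<(H+5)\mu .$$

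*Outer case.* Every option $(T^j_e,e)$ also occurs. By Lemma 3.9, $A$ avoids $N^j\setminus U^j$. Choose a table in the class with $x_j=(T^j_0,\bot)$. By (3), Bob's bundle $S$ satisfies
$$a^j(A)+b(S)\le a^j(M\setminus N^j)+b(T^j_0)+O(1)<(H+4)\mu .$$

Both cases contradict (2). Hence $C>K/m^6=2^{\Omega(m)}$. ∎

### 3.5 Extension to Randomized Mechanisms for XOS Bidders

The valuations above depend on the mechanism. By [Qiu26], such dependence is unavoidable for submodular bidders. With XOS valuations, we can store the table without knowing the mechanism.

**Theorem 3.10.** *Every universally truthful $(1/2+\varepsilon)$-approximation for two XOS bidders has cost $2^{\Omega(m)}$.*

*Proof.* Now let $K=\lfloor e^{cm}\rfloor$ and $\lambda=\eta/(4W)$. We define one distribution over profiles.

Draw $b$, and then draw $a^1,\dots,a^K$ independently given $b$. Let $z^j_e=\lfloor\bar a_e\rfloor-\lfloor a^j_e\rfloor$. Then $|z^j_e|\le W$, and $z^j(S)$ is within $m$ of $\bar a(S)-a^j(S)$.

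Draw $\tau$ uniformly from $\{\lambda,2\lambda,\dots,m\lambda\}$. Independently for each $j$, let $e_j=\bot$ with probability $1-1/L$, and otherwise let $e_j$ be a uniform item. Bob's value for a nonempty bundle is
$$v(S)=b(S)+\max\Big\{5\lambda m,\ \max_j\big(\tau+\lambda z^j(S)+3W\,\mathbf 1[e_j\in S]\big)\Big\}.$$
Each branch, including the term $b(S)$, is a nonnegative additive function plus a positive constant on nonempty bundles. Each branch is thus submodular, so $v$ is XOS. Also $b\le v\le b+\mu$.

Alice's valuation is $a=a^i$ for a uniform index $i$. Write $z=z^i$. The pair $(a,b)$ has the distribution of Section 3.2, so the expected optimum is at least $L\mu$.

Fix a deterministic truthful mechanism of cost at most $K/m^6$. We show that its expected welfare is at most $(H+10)\mu$. Since $\varepsilon L\ge12$, averaging over mechanisms then proves the theorem.

Define
$$u_0=\max_S\big(b(S)+5\lambda m\,\mathbf 1[S\ne\emptyset]-Q_a(S)\big),\qquad u_1=\max_{S\ne\emptyset}\big(b(S)+\lambda z(S)-Q_a(S)\big),$$
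and let $\Gamma=u_1+\tau-u_0$. Let $T^*$ have the largest $b$-value among the bundles attaining $u_1$. Let $N^*$ be the union of the nonempty bundles that come within $2W$ of attaining $u_1$. If $u_1=-\infty$, take both sets to be empty.

These objects depend only on $(a,b,\tau)$. Given $(a,b)$, we have $\Pr[|\Gamma|\le3W]=O(1/m)$.

*The good event.* Except with probability $\frac5{4L}+o(1)$, all of the following hold.

1. We have $e_i=\bot$, $\Gamma\ne0$ and $a(M)\le\bar a(M)+2m$, and $b$ is typical.
2. With $b,\tau,a^1,\dots,a^K$ fixed, the class of the table $(e_j)_j$ shatters $i$, and $a$ is decisive for its signature.
3. For every table, every branch $j\ne i$ gives Bob utility below $u_0$ on every nonempty bundle.

Item 1 fails with probability $1/L+o(1)$. Item 2 fails with probability $o(1)$, by Lemma 3.4.

For item 3, apply Lemma 3.2 with prices $Q_a$, and then (1). Except with probability $1/(4L)+o(1)$, every candidate $S$ and every $j\ne i$ satisfy $z^j(S)\le3m$. On a candidate, branch $j$ then adds at most $4\lambda m+3W<5\lambda m$ to $b(S)$. On any other bundle it adds at most $\lambda(W+1)m+3W<\eta m$, which is less than the gap.

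*Welfare on the good event.* Let $A$ and $S$ be the bidders' bundles.

If $\Gamma<0$, then either $S$ is empty or Bob's value comes from the branch $5\lambda m$. In both cases $z(S)\le5m$. Hence
$$a(A)+b(S)\le b(S)+\bar a(M\setminus S)+\big(a(M)-\bar a(M)\big)+\big(\bar a(S)-a(S)\big)\le(H+4)\mu .$$

If $\Gamma>0$, then $S$ attains $u_1$, so $b(S)\le b(T^*)$. Consider any table with $e_i=e\in N^*$. Some bundle containing $e$ gives Bob utility at least $u_1+\tau+W$, while bundles without $e$ give at most $u_1+\tau$. So he receives $e$. By item 2, $A$ must avoid $N^*$, and therefore
$$a(A)+b(S)\le b(T^*)+a(M\setminus N^*).$$

*Averaging.* We argue as in Lemma 3.6. Lowering $\ell_e$ from $2k$ to $2k-1$ preserves $Q_a$. It changes $b_e+\lambda z_e$ by at most $2W$, and $\Gamma$ by at most $3W$. Therefore
$$\Pr[\Gamma>0,\ e\in T^*\mid\ell_e=2k]\le\Pr[\Gamma>0,\ e\in N^*\mid\ell_e=2k-1]+O(1/m).$$
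Multiply by $\theta$, sum over $e$ and $k$, and account for the lower values and the noise. This gives
$$\begin{aligned}\mathbb E\Big[\mathbf 1[\Gamma>0]\big(b(T^*)+a(M\setminus N^*)\big)\Big]&\le\mathbb E\Big[\mathbf 1[\Gamma>0]\sum_{e:\,\ell_e\text{ odd}}L^{\ell_e}\Big]+2\mu\\&\le\Pr[\Gamma>0]\,H\mu+3\mu .\end{aligned}$$
The last step holds because the sum has mean $H\mu$ and standard deviation $O(\sqrt m)$.

So the good event contributes at most $(H+7)\mu$ to $\mathbb E[a(A)+b(S)]$. We always have $a(A)+b(S)\le\sum_e(L^{\ell_e}+1)$, which has mean $L\mu+m$ and standard deviation $O(\sqrt m)$. The complement of the good event therefore contributes at most $2\mu$. Since $v\le b+\mu$, the expected welfare is at most $(H+10)\mu$. ∎

**Discussion.** In every profile on which we bound welfare, Alice is additive. Her other valuations are used only to limit the number of menus. That limit relies on deterministic truthfulness, so our results do not cover mechanisms that are only truthful in expectation. They also leave open the best randomized ratio for two submodular bidders, and the best ratio for many bidders.

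## Appendix A. Verifying Submodularity

We use the following observation here and in Appendix B.

**Observation A.1.** *Let $k\ge1$. Suppose that $p$ maps the sets of size at least $k$ to $[0,Y]$, and that the marginals of $-p$ on these sets are nonnegative and nonincreasing. Then*
$$S\mapsto2Y\min(|S|,k)-\mathbf 1[|S|\ge k]\,p(S)$$
*is a submodular valuation.*

*Proof.* Marginals at sets of size below $k-1$ equal $2Y$. At size $k-1$ they lie in $[Y,2Y]$. At larger sets they lie in $[0,Y]$ and are nonincreasing. ∎

*Proof of Lemma 3.8.* Moving one item changes $\operatorname{val}$ by at most $W$, and $W(2R+2)\le\mu$. So every bundle within distance $2R+2$ of the target $X_j$ fits $a^j$. By Lemma 3.7(a), the sets $X_j$ are more than $2R+2$ away from each other and from $\emptyset$.

It follows that $F_x(\emptyset)=0$. It also follows that at most one term of $F_x$ is nonzero anywhere on four sets of the form $S$, $S\cup\{e\}$, $S\cup\{e'\}$, $S\cup\{e,e'\}$.

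The second differences of $t\mapsto(R-t)_+^2$ lie in $[0,2]$. So the mixed second differences of $F_x$ are at most $2\eta/m$, while those of $q$ equal $-2\eta/m$. The marginals of $F_x$ are at least $-2\eta R/m\ge-1\ge-b_e$. Hence $b+q+F_x$ is a submodular valuation.

In the outer case, $p_x(S)$ depends only on $S\setminus Z$, because no $e_j$ lies in $Z$. Each term of $p_x$ is a product of two nonnegative, nonincreasing, supermodular functions. Such a product again has these three properties.

Suppose that $|S\setminus Z|\ge2\rho$ and that $d$ terms of $p_x(S)$ are nonzero. By (5), the corresponding sets $U^j$ share at least $2\rho-2d\xi m\ge\rho$ items outside $Z$. This contradicts Lemma 3.7(b). So $p_x(S)\le D$ on all such sets.

By Observation A.1 on the ground set $M\setminus Z$, the function $G_x$ is a submodular valuation. It is at most $4D\rho\le m$. Thus $0\le v_x-b\le2\eta m+m\le\mu$. All values are dyadic with denominator $O(m)$, so $v_x$ lies in the domain. ∎

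## Appendix B. Counting Menus

For submodular domains, the bound of [Dob16] on the number of menus grows with the number of distinct prices. We need prices to precision $2^{-m}$, so that dependence is too costly. We first count coarse menus using his argument. We then refine the prices of only those bundles that an additive Alice could choose.

*Proof of Lemma 3.3.* Fix Bob's valuation $v$. Let $P(S)$ be the least price on Alice's menu of a bundle containing $S$, or $\infty$ if there is none. Let $\pi(S)=P(S)-P(\emptyset)\ge0$. Since valuations are monotone, Alice's bundle maximizes her value minus $\pi$ over all bundles, and she pays its $P$-price.

Put $B=2Wm$, and define
$$\pi_0(S)=\min\big(B,\lfloor4\pi(S)\rfloor/4\big),\qquad \pi_1(S)=2^{-m}\lfloor2^m\pi(S)\rfloor .$$
Call $S$ *relevant* if $\pi_0(S)\le Wm$ and $\pi_0(S')\ge\pi_0(S)+1$ for all $S'\supsetneq S$. The signature $\sigma(v)$ consists of $\pi_0$ and the restriction of $\pi_1$ to relevant bundles.

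**Decisive types.** If Alice is additive with item values in $[1,W]$, her bundle is relevant. Indeed, she weakly prefers it both to $\emptyset$ and to each of its supersets.

Call $a$ *decisive* if $a-\pi_1$ has a unique maximizer among the relevant bundles. Such a maximizer wins by at least $2^{-m}$, whereas $0\le\pi-\pi_1<2^{-m}$. It is therefore Alice's bundle. This proves part 1.

If $a$ is not decisive, then for some item $e$, the best relevant bundle containing $e$ ties with the best one omitting $e$. Given the other coordinates, this happens for at most one value of $a_e$. Alice's noise and a union bound over $e$ give part 2.

**Test valuations.** Let $Y=2^mB$. For $1\le k\le m$ and a function $y$ from $k$-sets to multiples of $2^{-m}$ in $[0,Y]$, define
$$w_{k,y}(S)=2Y\min(|S|,k)-\mathbf 1[|S|\ge k]\,p(S),\qquad p(S)=2^{k-|S|}\min_{S'\subseteq S,\ |S'|=k}y(S').$$
Adding an item at least halves $p$. So every marginal of $-p$ at $S$ is at least $p(S)/2$, and every marginal at a strict superset of $S$ is at most $p(S)/2$. By Observation A.1, $w_{k,y}$ is a submodular valuation. Its values have the allowed size and precision.

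Define the *score* of this test against $v$ to be
$$\max_S\big(w_{k,y}(S)-2Yk-\pi(S)\big).$$
A bundle that contains no $k$-set $S'$ with $y(S')<Y$ contributes at most $-B$ to this maximum.

For each $v$, record the transcripts of the mechanism against the following valuations of Alice.

1. The zero valuation. Her payment is then $P(\emptyset)$.
2. For each $k$ and each $t\in\{\frac14,\frac24,\dots,B\}$, the test with $y(S)=0$ if $\pi(S)\ge t$, and $y(S)=Y$ otherwise.
3. For each $k$ and each $t\in\{0,\frac14,\dots,Wm\}$, the test with $y(S)=t+\frac14-\pi_1(S)$ if $S$ is relevant and $\pi_0(S)=t$, and $y(S)=Y$ otherwise.

A record has at most $m^3$ transcripts, so there are at most $2^{m^3C}$ records. It suffices to show that valuations $v,v'$ with the same record have the same signature.

Use primes for the objects belonging to $v'$. The first transcript gives $P(\emptyset)=P'(\emptyset)$. By the rectangle property of protocols, each test built for $v$ produces the same transcript against $v'$ as against $v$. It therefore has the same score against both.

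A test of the second kind has score at most $-t$ against $v$. If some $k$-set had $\pi'(S)<t\le\pi(S)$, its score against $v'$ would exceed $-t$. So no such set exists, and by symmetry $\pi_0=\pi_0'$. In particular, the relevant bundles coincide.

A test of the third kind has score at most $-t-\frac14$ against $v$. To see this, consider three types of bundle:

- A $k$-set with $y(S)<Y$ contributes $-t-\frac14+\pi_1(S)-\pi(S)\le -t-\frac14$.
- A strict superset of such a set has $\pi\ge t+1$, by relevance.
- Every other bundle contributes at most $-B$.

Suppose that a $k$-set with $y(S)<Y$ had $\pi_1'(S)<\pi_1(S)$. Then $\pi'(S)<\pi_1(S)$, and the score against $v'$ would exceed $-t-\frac14$. By symmetry, $\pi_1$ and $\pi_1'$ agree on all relevant bundles. Thus $\sigma(v)=\sigma(v')$. ∎

## References

- **[AKSW20]** S. Assadi, H. Khandeparkar, R. Saxena, S. M. Weinberg. Separating the communication complexity of truthful and non-truthful combinatorial auctions. STOC 2020.
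- **[ALWZ20]** R. Alweiss, S. Lovett, K. Wu, J. Zhang. Improved bounds for the sunflower lemma. STOC 2020.
- **[BH11]** M.-F. Balcan, N. Harvey. Learning submodular functions. STOC 2011.
- **[BMW18]** M. Braverman, J. Mao, S. M. Weinberg. On simultaneous two-player combinatorial auctions. SODA 2018.
- **[Dob11]** S. Dobzinski. An impossibility result for truthful combinatorial auctions with submodular valuations. STOC 2011.
- **[Dob16]** S. Dobzinski. Computational efficiency requires simple taxation. FOCS 2016.
- **[DRV22]** S. Dobzinski, S. Ron, J. Vondrák. On the hardness of dominant strategy mechanism design. STOC 2022.
- **[DV13]** S. Dobzinski, J. Vondrák. Communication complexity of combinatorial auctions with submodular valuations. SODA 2013.
- **[EFN+19]** T. Ezra, M. Feldman, E. Neyman, I. Talgam-Cohen, S. M. Weinberg. Settling the communication complexity of combinatorial auctions with two subadditive buyers. FOCS 2019.
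- **[Fei09]** U. Feige. On maximizing welfare when utility functions are subadditive. SIAM Journal on Computing, 2009.
- **[FV10]** U. Feige, J. Vondrák. The submodular welfare problem with demand queries. Theory of Computing, 2010.
- **[MVV87]** K. Mulmuley, U. Vazirani, V. Vazirani. Matching is as easy as matrix inversion. Combinatorica, 1987.
- **[NS06]** N. Nisan, I. Segal. The communication requirements of efficient allocations and supporting prices. Journal of Economic Theory, 2006.
- **[Qiu26]** F. Qiu. The hardness of dominant strategy mechanism design, revisited. arXiv:2610.06773, 2026.
- **[QW24]** F. Qiu, S. M. Weinberg. Settling the communication complexity of VCG-based mechanisms for all approximation guarantees. STOC 2024.
- **[RST+21]** A. Rubinstein, R. Saxena, C. Thomas, S. M. Weinberg, J. Zhao. Exponential communication separations between notions of selfishness. STOC 2021.
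- **[RTWZ24]** S. Ron, C. Thomas, S. M. Weinberg, Q. Zhang. Communication separations for truthful auctions: breaking the two-player barrier. FOCS 2024.
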